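# Gapped Phases with a Gapped Boundary are Levin-Wen Phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every translation invariant, finite range spin Hamiltonian on $\mathbb Z^2$ that admits a gapped boundary lies in the gapped phase of a Levin-Wen model. Having a gapped boundary means that a connected hole of any shape can be cut into the system while keeping a unique ground state and a uniform gap, and that enlarging the hole by one site causes no orthogonality catastrophe. We do not assume commuting interactions, frustration freeness, vanishing correlation length, any entropy axiom, or any property of the anyons. From the ground states we construct a unitary fusion category $\mathcal C$, and a quasi-local automorphism that relates the given ground state to the Levin-Wen ground state of $\mathcal C$, up to ancillas. In particular, the irreducible anyon sectors of any such system are labelled by the simple objects of the Drinfeld center $Z(\mathcal C)$.

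## 1 Introduction

Levin and Wen associated an exactly solvable spin model to every unitary fusion category [LW]. It has long been conjectured that these models exhaust the two-dimensional gapped phases whose boundary can be gapped. The conjecture is supported by the physical theory of boundaries [KK] and by its counterpart for topological field theories [FT]. On the lattice it is a statement about ground states: they should be related to a Levin-Wen ground state by a quasi-local automorphism in the sense of [BMNS, NSY1].

The Levin-Wen side of this conjecture is now well understood. Bols and Kjær classified the irreducible anyon sectors of these models [BK1] and computed their fusion and braiding [BK2]. Haag duality is treated in [OPR, NPW].

Results showing that a given state *is* of Levin-Wen type have been confined to zero correlation length. Haah treated Pauli stabilizer codes [Ha]. Kim and Ranard [KR] mapped states to string-nets by a finite depth circuit, provided they satisfy the entanglement bootstrap axioms [SKK] exactly, both in the bulk and at a boundary. Liu and Zhao [LZ] characterised Levin-Wen wave functions by six exact axioms. The bootstrap axioms generally fail at non-zero correlation length, and are not even preserved by finite depth circuits. Kim and Ranard leave open whether every phase with a gapped boundary contains a state that satisfies them.

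In this paper we prove the conjecture for translation invariant, finite range Hamiltonians (Theorem 2.3), with gapped boundaries understood as in Definition 2.1. As a consequence, the classification of anyon sectors in [BK1] extends from the solvable models to all of these systems (Corollary 2.4).

We cut a periodic array of holes of size $n$ into the ground state and let $n\to\infty$. The main difficulty is that the dimensions of the blocks diverge, so that approximate entropy identities do not yield exact algebraic structure. We resolve this with a compactness property (Proposition 3.6). A piece of material between microscopic necks has boundedly many effective states, however large it is. The proof folds the material into a zigzag and uses monogamy of entanglement. Compactness gives finitely many string types, and lets us cut a strip of material into two uncorrelated halves. In the limit we obtain an exact Levin-Wen state. Stability of the Levin-Wen gap [BHM, NSY2] then transfers the conclusion to a finite $n$.

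Several ideas are borrowed. Punching holes to expose a string-net is the strategy of [KR]. Proposition 3.5 and Lemma 4.1 are counterparts of the isomorphism and simplex theorems of [SKK], here derived from the gap. Proposition 5.3 is close in spirit to the use of the Frobenius identity in [LZ].

Section 2 contains the definitions and the main theorem. In Section 3 we set up the scaling limit, and in Section 4 we show how to cut and glue the material. The fusion category is constructed in Section 5. Section 6 identifies the limiting state, and Section 7 completes the proof. Two geometric propositions are proved in Appendices A and B.

## 2 Gapped boundaries and the classification theorem

### 2.1 Hamiltonians with a gapped boundary

Each site of $\mathbb Z^2$ carries a copy of $\mathbb C^q$ with a distinguished unit vector $|0\rangle$. We write $\mathcal A_X$ for the observables on $X$, and $B_r(x)$ for balls in the supremum norm. Let $H=\sum_x h_x$ be a translation invariant finite range Hamiltonian. Let $\omega$ be a translation invariant ground state, with GNS vector $\Omega$ and GNS Hamiltonian $H_\emptyset$.

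A *boundary rule* of range $r$ assigns to each finite $K\subset\mathbb Z^2$ self-adjoint terms $h_x(K)\in\mathcal A_{B_r(x)}$ such that:

- $h_x(K)$ depends only on $K\cap B_r(x)$, in a translation covariant way, and $h_x(\emptyset)=h_x$;
- if $B_r(x)\subset K$, then $h_x(K)$ acts on the site $x$ alone and has $|0\rangle$ as its unique ground state.

On the GNS space of $\omega$ we put
$$H_K=H_\emptyset+\sum_x\big(h_x(K)-h_x\big).$$
A *hole* is a finite, possibly empty, subset of $\mathbb Z^2$ that is connected through nearest neighbours.

**Definition 2.1.** The pair $(H,\omega)$ *admits a gapped boundary* if there are a boundary rule and constants $\gamma,c_0,R>0$ with the following properties.

- **(B1)** For every hole $K$, the bottom of the spectrum of $H_K$ is a simple eigenvalue, separated from the rest of the spectrum by at least $\gamma$. We fix a unit eigenvector $\Omega_K$, with $\Omega_\emptyset=\Omega$.
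- **(B2)** If $K$ and $K\cup\{x\}$ are holes, there is $O\in\mathcal A_{B_R(x)}$ with $\|O\|\le1$ and $|\langle\Omega_{K\cup\{x\}},O\,\Omega_K\rangle|\ge c_0$.

Each component of the complement of a non-empty hole is a disk on the sphere, so topological order is no obstacle to (B1). Nothing is assumed about systems with several holes.

Condition (B2) says that moving the boundary at one place does not rearrange the state globally. By [BMNS, Section 3], it holds if $H_K$ and $H_{K\cup\{x\}}$ are joined by a uniformly gapped path whose derivative is uniformly bounded and supported near $x$. A similar condition appears in [Ch]. One may group sites into blocks before applying the definition, so only holes with features of a fixed minimal size need to be considered.

We record two consequences of (B1). If $B_{2r}(x)\subset K$, the spin at $x$ is in the state $|0\rangle$ in $\Omega_K$. If $K$ contains all sites within distance $3r$ of the boundary of a box $Q$, then no term couples $Q$ to its complement, and therefore
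$$\Omega_K=\iota_Q\otimes\iota_{Q^c}.\tag{2.1}$$

### 2.2 The Levin-Wen model

We follow [BK1]. Let $\mathcal C$ be a unitary fusion category, with quantum dimensions $d_a$ and $\mathcal D^2=\sum_a d_a^2$. Each vertex of the square lattice carries the space
$$\mathcal H_v=\bigoplus_{a,b,a',b'\in\operatorname{Irr}\mathcal C}\mathcal C(a\otimes b\to a'\otimes b'),\qquad \langle f,g\rangle=\frac{\operatorname{tr}(f^\dagger g)}{\sqrt{d_ad_bd_{a'}d_{b'}}}.\tag{2.2}$$
Each face $p$ carries a projector $B_p$, and these projectors commute. We use three facts from [BK1, Proposition 2.1, Section 4, Appendix B].

- **(LW1)** There is a unique state $\omega^{\mathcal C}$ with $\omega^{\mathcal C}(B_p)=1$ for all $p$.
- **(LW2)** On the four vertices of $p$, consider the subspace where labels match along the edges of $p$. The range of $B_p$ is the orthogonal complement, in this subspace, of the kernel of the map that composes the four morphisms.
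- **(LW3)** The marginal of $\omega^{\mathcal C}$ on a box has support projection $\prod B_p$, with $p$ running over the faces of the box. Any state satisfying these constraints agrees with $\omega^{\mathcal C}$ beyond a fixed distance from the boundary of the box.

**Example 2.2.** Levin-Wen models admit a gapped boundary. Identify sites with faces, and let $E_K$ be the set of edges that separate two faces of $K$. Take the following commuting terms: $1-B_p$ for $p\notin K$; the projector onto mismatched labels for each edge outside $E_K$; and the one-site projectors onto non-unit labels at both ends of each edge in $E_K$.

Projecting $\Omega$ onto unit labels on $E_K$ gives a zero energy vector, which is non-zero by (LW3). Deleting $K\neq\emptyset$ and $E_K$ leaves finitely many disks and one punctured plane. By [BK1, Section 4], the anyon type seen by a zero energy vector on the boundary of a large box does not depend on the box, and the trivial type determines the state. The projections onto the trivial type tend strongly to $1$ in the vacuum representation. This gives (B1) with $\gamma=1$.

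For $p\notin K$ adjacent to $K$, the vector $B_p\Omega_{K\cup\{p\}}$ has zero energy for $H_K$. Its squared norm is $\mathcal D^{-2}$, because only the unit loop in $B_p$ preserves a unit label on an edge of $p$. For $K=\emptyset$ the two ground vectors coincide. So (B2) holds with $O=1$.

### 2.3 Classification of phases with a gapped boundary

A *quasi-local automorphism* is a finite composition of unit time evolutions generated by time dependent interactions with at least stretched exponential decay. Finite depth circuits and spectral flows are examples [NSY1].

**Theorem 2.3.** *Suppose $(H,\omega)$ admits a gapped boundary. Then there is a unitary fusion category $\mathcal C$ such that, after grouping the sites periodically into finite cells,*
$$\omega\otimes\omega_0=(\omega^{\mathcal C}\otimes\omega_0')\circ\alpha .$$
*Here $\omega_0,\omega_0'$ are pure product states of finite dimensional ancillas, and $\alpha$ is a quasi-local automorphism.*

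Together with Example 2.2, this says that a gapped phase contains a system with a gapped boundary if and only if it contains a Levin-Wen model.

A representation is an *anyon representation* for $\omega$ if its restriction to every cone is unitarily equivalent to that of the GNS representation of $\omega$. An *anyon sector* is a unitary equivalence class of these.

**Corollary 2.4.** *If $(H,\omega)$ admits a gapped boundary, then its irreducible anyon sectors are in bijection with $\operatorname{Irr}Z(\mathcal C)$. In particular, they are finite in number.*

Both results are proved in Section 7.

**Remark 2.5.** The theorem reduces the classification of these phases to that of Levin-Wen models. Models with equivalent Drinfeld centers are related by a finite depth circuit [LVSV]. Conversely, given Haag duality in the form assumed in [BK2], the braided category $Z(\mathcal C)$ is an invariant of the phase [BK2, Og].

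## 3 Ground vectors

From now on $(H,\omega)$ admits a gapped boundary.

### 3.1 Moving the boundary

The first lemma uses the Gaussian filter of [HK].

**Lemma 3.1.** *There is a constant $C$ with the following property. If $K$ and $K\cup\{x\}$ are holes and $\ell\ge0$, then some unitary $u\in\mathcal A_{B_\ell(x)}$ satisfies $\|u\Omega_K-\Omega_{K\cup\{x\}}\|\le Ce^{-\ell/C}$.*

*Proof.* Write $H_1,H_2$ for the two Hamiltonians, shifted to have ground energy zero, and $\Omega_1,\Omega_2$ for their ground vectors. Put $\kappa=\langle\Omega_2,O\Omega_1\rangle$, with $O$ as in (B2). Let $g$ be the centered Gaussian density of variance $\ell$, and set
$$A=\int g(t)\,e^{itH_2}Oe^{-itH_1}\,dt .$$
By (B1), both $A\Omega_1-\kappa\Omega_2$ and $A^*\Omega_2-\bar\kappa\Omega_1$ have norm at most $e^{-\gamma^2\ell/2}$.

The integrand is the product of $e^{itH_2}e^{-itH_1}$ and $e^{itH_1}Oe^{-itH_1}$, and $H_2-H_1$ is uniformly bounded and supported near $x$. By the Lieb-Robinson bound, both factors are exponentially close to $\mathcal A_{B_\ell(x)}$ for $|t|\le\ell/C$. The remaining times have exponentially small weight. So we may replace $A$ by an element of $\mathcal A_{B_\ell(x)}$.

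Now $(|A|^2-|\kappa|^2)\Omega_1$ is exponentially small. Since $|A|+|\kappa|\ge c_0$, so is $(|A|-|\kappa|)\Omega_1$. Up to a phase, we can take for $u$ a unitary with $A=u|A|$. ∎

### 3.2 The scaling limit

**Convention 3.2.** We fix a free ultrafilter on $\mathbb N$ and take all limits in $n$ along it. In Sections 3 to 6 and in the appendices:

- A compact set $X\subset\mathbb R^2$ stands for the sequence of sets of spins $nX\cap\mathbb Z^2$. A *register* is a sequence of separable Hilbert spaces.
- Vectors, operators, density matrices and channels are bounded sequences of such objects on spins and registers.
- Vectors are identified if their difference tends to zero in norm. Density matrices are identified if their difference tends to zero in trace norm. The vectors on given systems then form a Hilbert space.
- An operator is *supported in* $X$ if, for each neighbourhood of $X$, it is supported there for almost all $n$. A projection has *finite rank* if its ranks are bounded in $n$.

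We write $\xi|_X$ for the marginal of $\xi$ on $X$. We say $\xi$ *agrees* with a unit vector $\eta$ on an open set if $\xi|_X=\|\xi\|^2\eta|_X$ for all its compact subsets $X$. In that case, any identity $A\eta=B\eta$ between operators supported in such an $X$ also holds for $\xi$.

A *shape* is a finite union of closed axis-parallel rectangles. A shape that is empty or has connected interior is again called a hole. For holes $L\subset L'$, add the $O(n^2)$ missing sites one at a time, keeping the hole connected. Lemma 3.1 with $\ell=\sqrt n$ gives a unitary $U_{L',L}$, supported in the closure of $L'\setminus L$, such that
$$U_{L',L}\,\Omega_L=\Omega_{L'}.\tag{3.1}$$
In particular, $\Omega_L$ and $\Omega_{L'}$ agree away from that closure.

Let $K$ be a shape whose boundary consists of disjoint simple curves. It need not be connected. We call its complement the *material*.

**Definition 3.3.** A vector is *ground* at a point $z$, with respect to $K$, if it agrees near $z$ with $\Omega_{K\cap Q}$ for a small square $Q$ centered at $z$. It is ground on an open set if it is ground at each of its points.

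By (3.1) the choice of $Q$ is irrelevant. In a ground vector, the spins of any compact subset of the interior of $K$ are in the state $|0\rangle$. We add such spins to regions, or drop them, without comment.

**Lemma 3.4.** *Let $\xi$ be ground at $z$, and let $N$ be a neighbourhood of $z$. Then some smaller neighbourhood is uncorrelated in $\xi$ with the systems outside $N$. The vectors that are ground at $z$ form a linear space, invariant under operators supported away from $z$.*

*Proof.* Add to $K\cap Q$ a thin frame along the boundary of a much smaller square around $z$. The result is a hole. After applying the unitary (3.1), the small square is in a pure state by (2.1). This unitary acts neither near $z$ nor outside $N$, which gives the first claim and the invariance. If $\xi_1,\xi_2$ are ground at $z$, so is $\xi_1\otimes e_1+\xi_2\otimes e_2$ for orthonormal vectors $e_1,e_2$ of a register. Applying $\langle e_1+e_2|$ gives linearity. ∎

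### 3.3 Extension and moves

A *junction* is an open polygonal disk $X$ with axis-parallel sides that is crossed transversally by $\partial K$ in $m\ge0$ disjoint arcs. Each arc cuts off a disk $K_j\subset K$, and the remaining disk is material.

A junction with $m\le1$ is a *patch*. A *straight strip* is a rectangle crossed by two horizontal arcs. A *strip* is a junction with $m=2$ that contains a straight strip between its two arcs.

**Proposition 3.5.** *Let $X\subset X'$ be two patches or two strips, such that each arc of $X'$ contains exactly one arc of $X$. For every compact $Z\subset X'$ there is a channel from a compact subset of $X$ to $Z$ with the following properties.*

1. *If $\xi$ is ground on $X'$, the channel maps the marginal of $\xi$ to $\xi|_Z$.*
2. *If $\xi$ is ground on $X$, the output is ground on the interior of $Z$.*
3. *The channel acts non-trivially only in an arbitrarily small neighbourhood of $X'\setminus X$.*

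*Moreover, a vector that is ground on a patch $X$ agrees with $\Omega_{K\cap\overline X}$ on all of $X$.*

The proof is given in Appendix A.

Suppose $K'$ is obtained by enlarging or shrinking $K$ within a compact subset of a patch $X$. Let $L,L'$ be holes that coincide with $K,K'$ on $\overline X$ and with each other elsewhere. By the last claim of the proposition, $U_{L',L}$ or $U^*_{L,L'}$ maps vectors that are ground for $K$ to vectors that are ground for $K'$. We call this unitary a *move*. Creating a new hole is a move. If $X$ is also a patch for $K'$, the inverse of the move is again a move.

### 3.4 Compactness

A *cross-section* of a junction is a segment through the material that meets two different arcs perpendicularly. Disjoint cross-sections divide the material into components. Those that do not reach the boundary of the junction are called *pieces*.

**Proposition 3.6.** *Let $\sigma_1,\dots,\sigma_k$ be disjoint cross-sections of a junction $X$. There are unitaries $U_i$, supported in arbitrarily small neighbourhoods of the $\sigma_i$, with the following property. For every piece $M$ and every $\varepsilon>0$ there is a finite rank projection $P$ on $M$ such that*
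$$\|(1-P)\,U_1\cdots U_k\,\xi\|\le\varepsilon\|\xi\|$$
*for all $\xi$ that are ground on $X$.*

The proof is given in Appendix B.

## 4 Cutting the material

### 4.1 Labels of a strip

For a strip $X$, let $\Sigma(X)$ be the convex set of compatible families of density matrices on the compact subsets of $X$ that are ground on $X$.

**Lemma 4.1.** *Restriction to a sub-strip is a bijection on these sets. The set $\Sigma(X)$ is a simplex with finitely many extreme points $\rho_a$, which are mutually orthogonal on every sub-strip. If $X$ is straight and $\xi$ has marginals $\rho_a$ on $X$, then each compact subset of $X$ is uncorrelated in $\xi$ with the systems outside $X$.*

*Proof.* Restriction is injective by Proposition 3.5(1), and surjective by (2) and (3). Since there are channels in both directions, the trace distance and the fidelity of two elements are the same on all compact sets that contain a sub-strip. We may therefore assume that $X$ is straight. The resulting metric on $\Sigma(X)$ is complete, and Proposition 3.6 with two cross-sections shows that it is totally bounded. So $\Sigma(X)$ is compact.

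Let $\rho$ be an extreme point, let $\xi$ have marginals $\rho$, and let $E$ denote the systems outside $X$. For $0\le B\le1$ on $E$, the vectors $B^{1/2}\xi$ and $(1-B)^{1/2}\xi$ are ground on $X$, and their marginals add up to $\rho$. Both marginals are therefore proportional to $\rho$. Thus expectations of products $A\otimes B$ factorise.

Enclose a given compact $Z\subset X$ in a piece $M$, with $U_1,U_2$ supported away from $Z$. Compress the state of $U_1U_2\xi$ on $ME$ by the projection $P$ of Proposition 3.6. The result is a finite matrix of operators on $E$, so factorisation of expectations makes it a product in trace norm. Letting $\varepsilon\to0$ gives $\xi|_{ZE}=\rho|_Z\otimes\xi|_E$.

In particular, an extreme point is a product on two separated sub-strips. The fidelity $F$ of two extreme points thus satisfies $F=F^2$, so distinct extreme points are orthogonal. By compactness there are finitely many of them, and by the Krein-Milman theorem $\Sigma(X)$ is their convex hull. ∎

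We call $a$ a *label* of the strip. If $G\subset X$ is compact and contains a sub-strip, orthogonality gives projections $P_a$ on $G$ with $\sum_aP_a=1$ and $\rho_a(P_b)=\delta_{ab}$. If $\xi$ is ground on $X$, then $P_a\xi$ has label $a$.

### 4.2 Splitting a strip

**Proposition 4.2.** *Let $X$ be a straight strip, and let $G\subset X$ be a closed rectangle that crosses the material. There is an isometry $W$ from the spins of $G$ to $R^-\otimes R^+$, where $R^\pm=\bigoplus_aR_a^\pm$ are registers of finite dimension for each $n$, with the following property. For each label $a$ there is a unit vector $\psi_a$, of label $a$ near $G$, such that*
$$W\psi_a=\alpha_a\otimes\beta_a .$$
*The vector $\alpha_a$ lives on $R_a^-$, the spins to the left of $G$, and a further register. The vector $\beta_a$ lives on the corresponding systems to the right.*

*Proof.* It suffices to construct an isometry $W_a$ for each label and to put $W=\sum_aW_aP_a$.

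Choose cross-sections $\sigma_0,\dots,\sigma_4$ from left to right, with unitaries $U_i$ as in Proposition 3.6. We take $U=U_1U_2U_3$ to be supported in $G$, and $U_0,U_4$ to be supported on either side of $G$. Let $M_-$ and $M_+$ be the pieces to the left and right of $\sigma_2$. Let $E_-$ consist of all spins to the left of $\sigma_1$ together with a register $\ell^2$, and define $E_+$ to the right of $\sigma_3$ in the same way.

Choose a *long* sub-strip that contains $G$ and lies between the supports of $U_0$ and $U_4$. Choose a *short* sub-strip that contains the support of $U_2$ and lies between those of $U_1$ and $U_3$. Let $\mathcal G_l\subset\mathcal G_s$ be the images under $U$ of the spaces of vectors with label $a$ on the long and on the short sub-strip. Both are closed subspaces. The space $\mathcal G_s$ is invariant under operators on $E_\pm$, so the projection $\Pi$ onto it commutes with them.

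Let $\lambda_l$ and $\lambda_s$ be the suprema, over unit vectors in these two spaces, of the largest Schmidt coefficient across $E_-M_-\,|\,M_+E_+$. We have $\lambda_l=\lambda_s=:\lambda$. Indeed, dilating the channels of Proposition 3.5 at the two ends of the short sub-strip turns a vector of $\mathcal G_s$ into one of $\mathcal G_l$, by isometries that act separately on the two sides.

We also have $\lambda>0$. For a unit vector $\xi$ of label $a$, Proposition 3.6 shows that $U_0\cdots U_4\xi$ is a norm limit of finite sums of product vectors over the four pieces and their complement. Contracting the complement with a suitable vector gives an element of $\mathcal G_l$ that is not orthogonal to all product vectors.

By a diagonal argument in $n$, the supremum is attained by some $\psi\in\mathcal G_l$, with top Schmidt vectors $m_\pm$. Put $\zeta=m_-\otimes m_+$. Every product vector $\zeta'$ satisfies $\|\Pi\zeta'\|\le\lambda\|\zeta'\|$, so
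$$\Pi\zeta=\lambda\psi,\qquad \langle m_\pm|\psi=\lambda m_\mp .\tag{4.1}$$
For an operator $B_-$ on $E_-$, these equations give
$$\lambda\|B_-\psi\|=\|\Pi B_-\zeta\|\le\lambda\|B_-m_-\|=\|\langle m_+|B_-\psi\|\le\lambda\|B_-\psi\|.$$
So equality holds throughout. If $B_-\psi\neq0$, it is after normalisation a maximiser in $\mathcal G_s$, with Schmidt vectors $B_-m_-$ and $m_+$. Repeating the argument on the right gives
$$\|B_-B_+\psi\|=\|B_-m_-\|\,\|B_+m_+\|.$$
Hence $\psi$ and $\zeta$ have the same expectations for all product operators on $E_-E_+$.

By the second equation in (4.1), the vector $m_\pm$ inherits from $\psi$ the conclusion of Proposition 3.6 on $M_\pm$. So there are finite rank projections on $E_-$ and $E_+$ that fix $\zeta$ up to any given error $\varepsilon$. By the first equation they fix $\psi$ up to $\varepsilon/\lambda$. It follows that $\psi|_{E_-E_+}=\zeta|_{E_-E_+}$ in trace norm, and this is a product state.

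By Uhlmann's theorem, an isometry from $M_-M_+$ to two registers maps $\psi$ to a product of purifications. Composing this isometry with $U$, and placing the remaining spins of $G$ in the register on their side, gives $W_a$. We take $\psi_a=U^*\psi$. ∎

We call $G$, together with these choices, a *cut*. Let $T$ consist of $R^-$ and a short stretch of the strip immediately to the left of $G$. A vector has a *standard end* of label $a$ if, for some such $T$, its marginal on $T$ is proportional to $\alpha_a|_T$. Ends facing the other way are defined using $\beta_a$.

By Lemma 4.1 applied to $\psi_a$, any shorter $T'$ is uncorrelated in $\alpha_a$ with the systems outside $T$. By Uhlmann's theorem the same holds in every vector with this marginal on $T$. As in Lemma 3.4, having a standard end of label $a$ is therefore a linear condition, preserved by operators supported elsewhere.

### 4.3 Junction spaces

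Let $J$ be a junction with $m\ge1$ arms of material, each of which ends in a cut. Its systems are the spins up to the cuts and the registers on its side of the cuts. For a choice of labels $\underline a$, let $V(J;\underline a)$ be the space of vectors on these systems that are ground and have standard ends with these labels. Put $V(J)=\bigoplus_{\underline a}V(J;\underline a)$.

Applying $W$ to a vector of label $a$ produces two standard ends of label $a$. Conversely, if $v$ and $v'$ have facing standard ends of label $a$, then $v\otimes v'$ has the marginal of $W\psi_a$ near the cut. So $W^*$ *glues* them to a vector of the same norm that has label $a$ near $G$.

**Proposition 4.3.**

1. *$V(J)$ is finite dimensional. It is one-dimensional if $m=1$. If $m=2$, then $V(J;a,b)$ is one-dimensional when $a$ and $b$ are restrictions of the same label of the strip, and is zero otherwise.*
2. *Let $\xi$ live on the systems of $J$ and on further systems $E$. If $\xi$ is ground on $J$ with standard ends, then $\xi\in V(J)\otimes E$.*
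3. *If a further cut divides $J$ into $J_1$ and $J_2$, then $W:V(J)\to\bigoplus_aV(J_1;a)\otimes V(J_2;a)$ is unitary, where $a$ is the label at that cut.*

*Proof.* Glue the appropriate vectors $\alpha_a$ or $\beta_a$ to all ends of $v\in V(J;\underline a)$. This gives a ground vector on a slightly longer junction, from whose marginals $v$ is recovered by cutting. Orthogonal vectors thus give orthogonal marginals.

For $m\ge2$, apply Proposition 3.6 with cross-sections beyond the cuts. At most $2\operatorname{rank}P$ orthogonal states can each have weight at least $1/2$ in $P$, so $V(J)$ is finite dimensional. The upper bounds for $m=1$ and $m=2$ follow from Proposition 3.5 and Lemma 4.1.

For (2), cover the systems of $J$ by finitely many overlapping small squares and sets $T'$, each uncorrelated with $E$. Measure $E$ in an orthonormal basis. On average over the outcomes, the conditional vectors have the correct marginals on these sets, up to an error that tends to zero with $n$. If $\xi$ had a non-zero component orthogonal to $V(J)\otimes E$, we could select an outcome for each $n$ so as to obtain a vector with the correct marginals that is not in $V(J)$. This contradicts the definition of $V(J)$.

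Cutting a ground vector and applying (2) gives the lower bounds in (1). It also shows that the isometry in (3) has range in the stated space. It is onto by gluing. ∎

An invertible move inside $J$ induces a unitary between the spaces of the old and the new junction.

## 5 The fusion category

### 5.1 Combs

Fix an integer $N$. The *body* is the rectangle of material $[-2,0]\times[-N,N]$, with one horizontal arm attached to its left side. This arm is called the *stem*, and it ends in a cut with label set $I$.

A *tooth* is a horizontal arm attached to the right side of the body, together with a cut at its end and a label. A *comb* $s$ is a finite set of disjoint teeth. The body with these teeth is a junction. Its junction space
$$\mathcal H(s)=\bigoplus_{x\in I}V(x;s)$$
is graded by the label of the stem. By Proposition 4.3(1), $\mathcal H(s)$ is one-dimensional if $s$ is empty or a single tooth. The degree of a single tooth is called its *type*. As the label of a tooth varies, each type occurs exactly once.

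Let $Y\subset(-N,N)$ be an open interval of heights. A *band operator* in $Y$ is an operator supported in a compact subset of $(-2,\infty)\times Y$, including the registers there.

**Lemma 5.1.** *Let $s,t$ be combs in $Y$, and let $u$ be a comb outside $Y$.*

1. *The compression of a band operator to a map $T:\mathcal H(s)\to\mathcal H(t)$ determines its compression to a map $\mathcal H(s\cup u)\to\mathcal H(t\cup u)$. We denote the latter by $T\cup\mathrm{id}_u$.*
2. *Every graded map $T$ arises in this way.*
3. *The assignment $T\mapsto T\cup\mathrm{id}_u$ is linear and respects composition and adjoints. Maps associated to disjoint intervals commute.*

*Proof.* Consider finitely many band operators. By invertible moves, dig two L-shaped slits into the body, inside the band but outside the supports of these operators. The slits start on the line $\{0\}\times\mathbb R$ near the two ends of $Y$, run to the left, and turn towards each other. They leave only a short horizontal arm between them.

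Cut this arm. By Proposition 4.3(3), we get a unitary
$$\mathcal H(s\cup u)\cong\bigoplus_yV_{\rm out}(u;y)\otimes V_{\rm in}(y;s),$$
implemented by an operator that does not depend on $s$ or $u$. The given band operators act only on the inner systems. Their compressions therefore have the form $\bigoplus_y1\otimes T_y$, with $T_y$ independent of $u$.

For $u=\emptyset$ the outer junction is a strip. By Proposition 4.3(1), the families $(T_y)$ then correspond exactly to the graded maps $T$. This proves (1). Performing the moves and the cut, applying $\bigoplus_yT_y$, and undoing the cut and the moves is a band operator. It maps $\mathcal H(s\cup u)$ into $\mathcal H(t\cup u)$. This proves (2), and (3) follows from this description. ∎

### 5.2 The tensor product

We now follow the usual passage from a locally constant assignment on intervals to a monoidal category, cf. [Lu, Section 5.4.5].

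A *marked tooth* is a tooth together with a unit vector in its space. Two marked teeth of the same type are related by the unitary that matches their marks. A *placement* of a word $x_1\cdots x_k$ in $I$ is a comb of marked teeth with these types, listed from top to bottom. Replacing one tooth by another of the same type, between the same neighbours, gives a unitary by Lemma 5.1.

Given finitely many placements of a word, choose a placement $s_0$ that lies above all of them. Each is taken to $s_0$ by replacing its first tooth, then its second, and so on. These unitaries are compatible with any replacement of the $i$th tooth. Such a replacement commutes with the first $i-1$ steps, which take place in bands disjoint from its own, and it is absorbed in the $i$th step. Hence all placements of a word have canonically isomorphic spaces.

Let $\mathcal C$ be the category whose objects are finite direct sums of words, and whose morphisms are the graded maps between these spaces. The tensor product of words is concatenation. For morphisms $T$ and $T'$, place the source and target of $T$ in an interval $Y$, and those of $T'$ in an interval $Y'$ below $Y$. Put
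$$T\otimes T'=(T\cup\mathrm{id})(\mathrm{id}\cup T').$$
By Lemma 5.1 this does not depend on the placements within $Y$ and $Y'$, and it is unchanged when either interval is enlarged. It is thus independent of all choices. Functoriality follows from Lemma 5.1(3), and associativity follows by using three intervals.

So $\mathcal C$ is a semisimple $\mathrm C^*$-tensor category with simple objects indexed by $I$. Its unit $\mathbf 1$ is the empty word, which is simple.

### 5.3 Duals

**Proposition 5.2.** *$\mathcal C$ is a unitary fusion category.*

*Proof.* Close off the stem with a cap of material. The cap is a junction with one arm, so its space is one-dimensional. Cutting a ground vector of the capped body without teeth shows that the label of the cap is the degree of $\mathcal H(\emptyset)$.

The capped body with two teeth is a strip. By Proposition 4.3, for each simple $a$ there are therefore simple $b,b'$ with $\mathbf 1\subset a\otimes b$ and $\mathbf 1\subset b'\otimes a$. In particular the fusion ring is transitive, so the Frobenius-Perron dimension $d$ is additive and multiplicative [EGNO, Proposition 3.3.6].

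We show by an elementary argument that any non-zero $e:a\otimes b\to\mathbf 1$ is an evaluation map. (See [EP] for related results on braided categories.) Consider
$$\mathcal C(x\to b\otimes y)\longrightarrow\mathcal C(a\otimes x\to y),\qquad f\mapsto(e\otimes\mathrm{id}_y)(\mathrm{id}_a\otimes f).\tag{5.1}$$
The kernel consists of the morphisms that factor through a certain subobject $k(y)\subset b\otimes y$. The assignment $k$ is additive, and it satisfies $k(\mathbf 1)=0$ and $k(y)\otimes z\subset k(y\otimes z)$.

Let $y$ be a simple object maximising $\theta(y)=d_{k(y)}/d_y$, and choose $z$ with $\mathbf 1\subset y\otimes z$. Then $\theta(y\otimes z)\ge\theta(y)$. But $\theta(y\otimes z)$ is an average of values of $\theta$ on simple objects, in which $\theta(\mathbf 1)=0$ has positive weight. Hence $\theta=0$, and (5.1) is injective.

Sum the dimensions of both sides of (5.1) over simple $x,y$, with weights $d_xd_y$. This gives $d_b\le d_a$. The mirror image argument gives $d_a\le d_b$. So (5.1) is bijective.

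Let $c:\mathbf 1\to b\otimes a$ be the preimage of $\mathrm{id}_a$. This is one zigzag identity. The other holds because $(\mathrm{id}_b\otimes e)(c\otimes\mathrm{id}_b)$ and $\mathrm{id}_b$ have the same image $e$ under (5.1). ∎

### 5.4 Vertices as morphisms

A *vertex* $D$ is a junction to the right of the body, formed by a rectangle of material with horizontal slits entering from the left and from the right. Its arms end in cuts, and may have different lengths. Let $s$ and $t$ be the combs whose teeth have the heights and cuts of the left and of the right arms of $D$.

Starting from the comb $t$, perform three operations.

1. Shorten the slits between the teeth of $t$, from the left, until they are the right slits of $D$.
2. Create new slits that run from the body to the ends of the left slits of $D$.
3. Cut the left arms of $D$.

By Proposition 4.3, this defines an isometry
$$\Delta_D:\mathcal H(t)\to\bigoplus\mathcal H(s)\otimes V(D),$$
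where the sum is over the labels of $s$. For $f\in V(D)$ with definite labels, put $\Lambda(f)=\langle f|\Delta_D$. After choosing marks, this is a morphism $t\to s$. It is given by a band operator, so in the presence of other teeth it acts as $\mathrm{id}\otimes\Lambda(f)\otimes\mathrm{id}$.

For fixed labels, define an operator on $\mathcal C(t\to s)$ by
$$\Gamma_D(T)=\sum_f\operatorname{tr}\big(\Lambda(f)^\dagger T\big)\,\Lambda(f),$$
where $f$ runs over an orthonormal basis.

**Proposition 5.3.** *Suppose $D$ has two left arms, of types $a,b$, and two right arms. Suppose its left slit ends before its right slit begins. Then $\Gamma_D=d_ad_b/\mathcal D^2$.*

*Proof.* Call a vertex a *fork* if it has one left arm and two right arms, and a *join* if it has two left arms and one right arm. For a fork no hole is created, so $\Delta$ is unitary. If the left arm has type $y$, the morphisms $\Lambda(f)$ then form a complete orthogonal family of coisometries onto $y$. Hence $\Gamma=d_y$ for a fork.

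Now let $D_0$ be a join. To fix notation, let its left arms be cut at abscissa $1$ and its right arm at abscissa $2$, and let its slit $S$ end at $3/2$. Attach a fork on the right, whose slit $S'$ lies strictly above $S$ and begins at $5/2$, and whose arms are cut at $3$. Give the upper right arm the type $y$ and the lower right arm the unit type. The fork then contributes a single unitary $y\otimes\mathbf 1\to y$. So by Proposition 4.3(3), the combined vertex has $\Gamma=\Gamma_{D_0}$ on $\mathcal C(y\to a\otimes b)$.

Lengthen $S$ up to $5/2$ and $S'$ back to $3/2$. By (3.1) and Proposition 3.5, this changes $\Delta$ only by the unitary that these moves induce on the junction space of the combined vertex. So $\Gamma$ is unchanged.

Cut the arm between the two overlapping slits, and call its type $e$. The vertex now consists of a join acting on the lower right arm, followed by a fork acting on $y\otimes e$. Its morphisms are
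$$(g\otimes\mathrm{id}_b)(\mathrm{id}_y\otimes c),\qquad c:\mathbf 1\to e\otimes b,\quad g:y\otimes e\to a .$$
Only $e=\bar b$ contributes, and each $c$ is a multiple of the standard coevaluation. Let $\mu_b\ge0$ be the sum of the squared moduli of these multiples. It depends neither on $a$ nor on $y$. Bending a strand with the standard coevaluation is unitary for the trace inner products, and the fork has $\Gamma=d_a$. Therefore $\Gamma_{D_0}=d_a\mu_b$.

Placing $S'$ below $S$ gives in the same way $\Gamma_{D_0}=d_b\mu'_a$. Every $a\otimes b$ contains some $y$, so $\mu_b/d_b=\mu'_a/d_a$ is a constant $\mu$. Since $\Delta_{D_0}$ is an isometry,
$$d_y=\sum_{a,b}\mu\,d_ad_b\dim\mathcal C(y\to a\otimes b)=\mu\,\mathcal D^2d_y .$$
So every join has $\Gamma=d_ad_b/\mathcal D^2$.

Finally, cut $D$ into a join and a fork. Composition with the coisometries of the fork identifies $\mathcal C(t\to s)$ unitarily with an orthogonal sum of spaces $\mathcal C(y\to a\otimes b)$. The claim follows. ∎

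## 6 The limiting state

For integers $i,j$ with $i+j$ even, define slits and cells by
$$S_{ij}=[j+\tfrac34,\,j+\tfrac94]\times[i-\tfrac18,\,i+\tfrac18],\qquad v_{ij}=[j,j+1]\times[i-1,i+1].$$
The cells tile the plane. The material of a cell has two left arms and two right arms, and we cut these within distance $1/16$ of the sides of the cell. Each cell is then a vertex as in Proposition 5.3. The cells and arms form a square lattice, rotated by $45^\circ$, whose faces are the slits. We make all choices periodically.

Starting from $\Omega$, create all slits and perform all cuts. For a finite set of cells, only finitely many of these operations matter. By Proposition 4.3, the resulting marginal is supported on $\bigotimes_vV(v)$ and has matching labels on every arm. These marginals define a periodic state $\varphi$ of a spin system with the finite dimensional local spaces $V(v)$.

**Proposition 6.1.** *There are a unitary fusion category $\mathcal C$ and coisometries $\mathcal J_v:V(v)\to\mathcal H_v$ such that $\varphi$ is the image of $\omega^{\mathcal C}$ under $\bigotimes_v\mathcal J_v^*$.*

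*Proof.* Fix $N$, and let $\mathcal C$ be the category of Section 5. Choose a mark for each label of each arm. For $f\in V(v)$ with left types $a,b$ and right types $a',b'$, put
$$\mathcal J_vf=\mathcal D\,\Big(\frac{d_{a'}d_{b'}}{d_ad_b}\Big)^{1/4}\Lambda(f)^\dagger\in\mathcal C(a\otimes b\to a'\otimes b').\tag{6.1}$$
This is linear in $f$. Proposition 5.3 and (2.2) give $\mathcal J_v\mathcal J_v^*=1$.

Consider the island of material made of the body, a capped stem and the rectangle $[0,N+2]\times[-N,N]$, surrounded by a hole. For $1\le j\le N$, let $K^{(j)}$ consist of this hole and of the slits at heights $|i|<N$ that meet the abscissae $[j,N]$. For the slits that cross abscissa $j$, we move the left end to abscissa $0$. Let $\xi_j$ be obtained from $\Omega$ by creating the components of $K^{(j)}$, and then cutting the stem and all arms at abscissae $j,\dots,N$.

Away from the edges of the island, $\xi_1$ has the marginals of $\varphi$. The vector $\xi_N$ lies in $\bigoplus_t\mathcal H(t)\otimes E$, where $E$ denotes the remaining systems. By (3.1), $\xi_{j-1}$ is obtained from $\xi_j$ by applying $\Delta_v$ for all vertices $v$ in the column $[j-1,j]$. An unpaired top or bottom arm counts here as a vertex with one left and one right arm.

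Hence, for $h\in\mathcal H(s)$ and $\eta\in E$,
$$\Big\langle h\otimes\bigotimes_vf_v\otimes\eta,\ \xi_1\Big\rangle=\big\langle h\otimes\eta,\ \Lambda_1\Lambda_2\cdots\Lambda_{N-1}\,\xi_N\big\rangle,\tag{6.2}$$
where $\Lambda_j$ is the tensor product of the morphisms $\Lambda(f_v)$ in the column $[j,j+1]$.

The right hand side depends on the $f_v$ only through the composite morphism. First, it vanishes if some $f_v$ lies in $\ker\mathcal J_v$. So $\xi_1$ lies in the range of each $\mathcal J_v^*$.

Second, consider the four cells around a face $p$, with fixed outer labels. The weights in (6.1) cancel on the four edges of $p$, because each is a left arm of one cell and a right arm of another. So by (6.2), the image of $\xi_1$ under $\bigotimes\mathcal J_v$ is orthogonal to the kernel of the composition map. By (LW2) it is fixed by $B_p$. This holds for all faces away from the edges of the island.

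It remains to let $N\to\infty$. The rank of $\mathcal C$ is the number of labels of an arm, and $\dim\mathcal H_v\le\dim V(v)$. So only finitely many fusion rules occur. Given fusion rules are realised by finitely many unitary fusion categories, up to unitary equivalence. This follows from Ocneanu rigidity [ENO] and the uniqueness of unitary structures [Re].

Along a subsequence, $\mathcal C$ is therefore fixed. Translate the islands by periods of $\varphi$ so that they exhaust the plane, and pass to a further subsequence along which every $\mathcal J_v$ converges. The limits map $\varphi$ to a state satisfying all the constraints $B_p$. This state is $\omega^{\mathcal C}$ by (LW1). ∎

## 7 Equivalence of phases

### 7.1 A parent Hamiltonian at finite scale

We now leave Convention 3.2 and consider a single large $n$. The slits are created by unitaries with disjoint supports. Each cut is implemented by a unitary that fills two ancilla registers, one in each adjacent cell, and resets the spins of $G$ to $|0\rangle$.

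So a periodic finite depth circuit turns $\omega$, tensored with ancillas, into a periodic state $\omega_n$ on the lattice of cells. Embed $V(v)$ isometrically and periodically in the Hilbert space of the cell, using representatives of an orthonormal basis. By construction, $\omega_n-\varphi$ tends to zero along the ultrafilter, in trace norm on each finite set of cells.

Let $1-k_p$ be the support projection of $\varphi$ on the four cells around the face $p$, and put $H_0=\sum_pk_p$. This Hamiltonian is periodic. By Proposition 6.1 and (LW3), $1-k_p$ is the image of $B_p$ under one-site isometries. So the $k_p$ commute, and $H_0$ satisfies the hypotheses of the following theorem uniformly in $n$.

**Theorem 7.1** (special case of [NSY2, Section 2.2]). *Let $H_0$ be a finite range commuting projector Hamiltonian on $\mathbb Z^2$ with a zero energy state $\varphi$. Suppose that every state with zero energy in a box agrees with $\varphi$ at distance at least $r_0$ from the boundary of the box. Then there is $\delta>0$, depending only on the range and on $r_0$, such that the following holds. Let $\Phi=\sum_{x,\ell}\Phi(x,\ell)$ have self-adjoint terms $\Phi(x,\ell)\in\mathcal A_{B_\ell(x)}$ of norm at most $\delta e^{-\ell}$. Then $\varphi\circ\alpha_\Phi$ is a ground state of $H_0+\Phi$, where the quasi-local automorphism $\alpha_\Phi$ is the spectral flow along $H_0+s\Phi$, $0\le s\le1$.*

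**Lemma 7.2.** *For suitable $n$ there is a periodic Hamiltonian $H'=\sum_pk_p'$, with $k_p'\ge0$ and $\omega_n(k'_p)=0$, such that $H'-H_0$ satisfies the bound of Theorem 7.1 with $\delta/2$ in place of $\delta$.*

*Proof.* Let $\Omega_n$ be the GNS vector of $\omega_n$. Fix a face $p$, and put $\ell_j=10^j\ell_0$ with $\ell_0$ a large constant.

For $j\ge1$, take a box $Q$ of the original lattice that contains the cells within distance $\ell_{j-1}$ of $p$ and is contained in those within distance $\ell_j$, with margins proportional to $n\ell_j$. By Lemma 3.1 and (2.1), a unitary $U$ supported in these margins brings $Q$ into a pure state $\iota_Q$, up to an error $\eta_j=Ce^{-n\ell_j/C}$.

Tensor the projection $U^*|\iota_Q\rangle\langle\iota_Q|U$ with the projections onto the initial states of the ancillas in $Q$, and conjugate by the circuit. We obtain a projection $q_j$, supported within distance $\ell_j$ of $p$, such that
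$$\|(1-q_j)\Omega_n\|\le\eta_j,\qquad\|Aq_j\|\le\|A\Omega_n\|+\eta_j\|A\|$$
for all $A$ supported within distance $\ell_{j-1}$ of $p$.

Put $A_0=k_p$ and $A_j=A_{j-1}(1-q_j)$. Let $\eta_0=\|k_p\Omega_n\|$, which tends to zero along the ultrafilter. Then
$$\|A_j\Omega_n\|\le\eta_j,\qquad\|A_j-A_{j-1}\|\le\eta_{j-1}+\eta_j .$$
So the $A_j$ converge to an operator $A_\infty$ that annihilates $\Omega_n$. Define
$$k_p'=A_\infty^*A_\infty=k_p+\sum_{j\ge1}\big(A_j^*A_j-A_{j-1}^*A_{j-1}\big),$$
and extend periodically. The $j$th term has range $\ell_j$ and norm at most $2(\eta_{j-1}+\eta_j)$. For suitable $n$ this is at most $\frac\delta2e^{-\ell_j}$ for all $j$. ∎

### 7.2 Proof of the classification theorem

*Proof of Theorem 2.3.* Fix $n$ as in Lemma 7.2. Let $A$ be a local self-adjoint observable, and let $\widehat A$ be the sum of its translates over the lattice of cells. For small $|t|$, Theorem 7.1 applies to $\Phi_t=H'-H_0+t\widehat A$. It gives a periodic ground state $\varphi_t=\varphi\circ\alpha_{\Phi_t}$ of $H'+t\widehat A$.

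The function $t\mapsto\varphi_t(A)$ is continuous. Indeed, the finite volume spectral flows depend continuously on $t$, and they converge on local observables uniformly in $t$ [NSY1].

A periodic ground state minimises the energy per cell among periodic states [BKR]. Comparing with $\omega_n$ gives
$$t\,\varphi_t(A)\le\varphi_t(k_p')+t\,\varphi_t(A)\le\omega_n(k'_p)+t\,\omega_n(A)=t\,\omega_n(A).$$
Letting $t\to0$ from both sides yields $\varphi_0(A)=\omega_n(A)$. Since $A$ was arbitrary, $\omega_n=\varphi\circ\alpha_{\Phi_0}$.

Up to ancillas, $\omega_n$ is related to $\omega$ by a finite depth circuit. By Proposition 6.1, $\varphi$ is related to $\omega^{\mathcal C}$ by one-site unitaries, again up to ancillas. Composing these three automorphisms proves the theorem. ∎

*Proof of Corollary 2.4.* The claim holds for $\omega^{\mathcal C}$ by the main theorem of [BK1]. Quasi-local automorphisms induce bijections of anyon sectors [NO]. So does periodic grouping of sites, which changes cones only by a linear map and a bounded error.

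It remains to check that ancillas in a pure product state, with GNS representation $\pi_0$, do not change the sectors. Let $\pi$ be an irreducible anyon representation of the enlarged system. On the ancillas of any cone it is a multiple of $\pi_0$. Covering the plane by two cones gives $\pi\cong\pi'\otimes\pi_0$, where $\pi'$ is irreducible and quasi-equivalent to the vacuum representation on every cone.

Cone algebras of gapped ground states are infinite factors [Og, Lemma 5.3], and the commutant of a cone algebra contains another cone algebra. The commutants are thus properly infinite, so these quasi-equivalences are unitary equivalences. Hence $\pi'\mapsto\pi'\otimes\pi_0$ is a bijection of irreducible anyon sectors. ∎

## A Proof of Proposition 3.5

### A.1 Adding one rectangle

Let $X$ be an open polygonal disk. Let $Q$ be a closed rectangle such that $\partial Q\cap X$ is a single arc $\beta$, with complementary arc $\beta'$. Assume either that $Q$ misses $K$, or that $\partial K$ crosses $Q$ in a single arc running from $\beta$ to $\beta'$. Let $L$ be the intersection of $K$ with a slightly larger rectangle, and suppose that $\xi$ agrees with $\Omega_L$ near $Q$. We recover the marginal of $\xi$ on a given compact $Z\subset X\cup\operatorname{int}Q$.

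For small $\epsilon$, let $F$ be the closed $\epsilon$-neighbourhood of $\partial Q$, and let $N_k$ be the closed $k\epsilon$-neighbourhood of $\beta'$. We may assume that $Z$ misses $N_5$ and that $\overline{F\setminus N_2}\subset X$. Our assumptions make each of
$$L_1=L\cup\overline{F\setminus N_2},\qquad L_2=L\cup F,\qquad L_3=L\cup(F\cap N_4)$$
a hole. By (3.1),
$$U_{L_2,L_3}^*\,U_{L_2,L_1}\,U_{L_1,L}\,\xi=U_{L_3,L}\,\xi .$$
The right hand side has marginal $\xi|_Z$ on $Z$. On the left, $U_{L_2,L_1}$ is supported in $N_2$, and $U_{L_2,L_3}$ is supported away from $N_3$. After the first two unitaries have acted, $Q$ is in the fixed pure state $\iota_Q$ of (2.1).

The following channel therefore maps the marginal of $\xi$ on a compact subset of $X$ to $\xi|_Z$.

1. Apply $U_{L_1,L}$.
2. Discard all spins in $Q\cup N_3$, and prepare the marginal of $\iota_Q$ on $Q\setminus N_3$.
3. Apply $U^*_{L_2,L_3}$ and restrict to $Z$.

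### A.2 The general case

Shrinking $X$ and $X'$ slightly, choose a fine rectangular grid whose lines contain their sides but no segment of $\partial K$. Grid cells in the interior of $K$ can be ignored.

Add to $X$ first the grid cells along the arcs of $X'$, proceeding outwards from $X$ along each arc. Then add the remaining ones. As for any tiling of a disk, this can be done so that each new grid cell meets the previous union in a single arc. Each new grid cell, enlarged slightly across its shared sides, is a rectangle $Q$ as in Section A.1. Composing the channels gives (1) and (3), provided the grid is so fine that $\xi$ agrees with the appropriate $\Omega_L$ near each grid cell.

Apply this to a patch $X'$, taking for $X$ a small square, centered on the arc if there is one. The vectors $\xi$ and $\Omega_{K\cap\overline{X'}}$ agree on $X$ and are both ground on $X'$. So they agree on $X'$. This is the last claim of the proposition. It also shows that the grid can be chosen independently of $\xi$.

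For (2) it suffices to consider one step. Away from $Q\cup F$ nothing changes. Near $Q\cup F$, the output depends only on the input on the intersection of $X$ with a small neighbourhood of $Q$. That intersection is a patch, so the input agrees there with $\Omega_L$. The output therefore agrees near $Q\cup F$ with the output for $\Omega_L$, which is the marginal of $\Omega_L$ by (1). ∎

## B Proof of Proposition 3.6

### B.1 Holes that almost touch

Let $K_1,\dots,K_m$ be the parts of $K$ in the junction. By Proposition 3.5, $\xi$ agrees with $\Omega_{K_j}$ on the complement in $X$ of the other parts. We take $\|\xi\|=1$.

Mark the midpoint $z_i$ of each cross-section, and one interior point of each piece. For a lattice site $x$, let $\varrho(x)$ be its distance in lattice units to the nearest marked point. Let $w$ be a large number, independent of $n$. Let $\mathcal B$ be the union of the balls of radius $10w$ around the marked points. Its Hilbert space has a dimension $N_w$ that is bounded in $n$.

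We will enlarge the sets $nK_j$ to lattice holes $A_j$. Call such a family *admissible* if:

- the sites added to $nK_j$ have $\varrho\ge w$, and stay at distance of order $n$ from $n\partial X$ and from the other $nK_i$;
- the sets $\bigcup_{x\in A_j}B_{c\varrho(x)}(x)$ are pairwise disjoint.

The families used below consist of polygons, with arbitrary slopes, that meet only at marked points and at positive angles. They are modified near these points on the scale $w$. So they are admissible for all large $w$, with a small constant $c$ that depends only on the polygons. A polygon is represented by the sites within distance $2$ of it.

To add a site $x$ we use Lemma 3.1 with $\ell=c\varrho(x)$, and call the resulting unitary a *gate*. The total error is at most
$$\varepsilon_w=\sup_n\sum_{\varrho(x)\ge w}Ce^{-c\varrho(x)/C},$$
which tends to zero as $w\to\infty$. We write $\approx$ for equality up to $O(\varepsilon_w)$.

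Let $\xi(A)$ be the vector obtained from $\xi$ by growing an admissible family $A$. Gates of different holes commute, and those of the $j$th hole map $\Omega_{K_j}$ approximately to $\Omega_{A_j}$. This has two consequences.

- **(i)** Up to $\approx$, the vector $\xi(A)$ does not depend on the order of growth. If $A\subset A'$ are admissible, then $\xi(A)$ and $\xi(A')$ are related by the gates at the sites of $A'\setminus A$.
- **(ii)** Up to $\approx$, all spins of a fixed compact subset of $X$ that lie at depth more than $2r$ in some $A_j$ are jointly in the state $|0\rangle$.

### B.2 Necks, lenses and zigzags

*Necks.* On both sides of $z_i$, attach to the hole a thin isosceles triangle with axis along $\sigma_i$ and apex $z_i$. Add the sites of all these triangles in order of decreasing distance from their apex. Let $U_i$ be the product of the gates near $\sigma_i$.

This definition does not involve $w$. For each large $w$, stopping at distance $w$ gives an admissible family, and the remaining gates act within $\mathcal B$.

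*Lenses.* Fix a piece $M$. Join its interior marked point to each $z_i$ on its boundary by a *lens*, that is, a thin polygon with its two tips at these points. The lenses meet each other and the triangles only at tips. Each remaining component of $M$ borders on exactly one hole. Add it to that hole, omitting the sites with $\varrho<w$.

*Zigzags.* Each lens now lies between two holes, say $A_1$ and $A_2$. Divide it lengthwise into five lenses with the same tips. Call them $M_1,S_1,M_2,S_2,M_3$, in order from $A_1$ to $A_2$.

Add $S_1$ to $A_2$ and $S_2$ to $A_1$ as follows. At the first tip, $S_2$ stops at distance $4w$. The lens $S_1$ continues to distance $2w$, where it is joined to $A_2$ by a path around the end of $S_2$. At the second tip the roles are exchanged. The material then runs through $M_1$, back through $M_2$, and forward again through $M_3$.

Do this in every lens, and let $\Psi$ be the resulting vector. For small $c$, all gates used for the lenses and zigzags act within $M\cup\mathcal B$.

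### B.3 Monogamy

Widen a lens slightly into the two adjacent holes, keeping its tips. Divide it along the middle lines of $S_1$ and $S_2$ into three sets $R_i\supset M_i$. Remove $\mathcal B$ from $R_1$ and $R_3$, and add all of $\mathcal B$ to $R_2$.

Remove $S_1$ and its connecting path from $A_2$. Then add to $A_1$ the sites of $M_1\cup S_1\cup M_2$ with $\varrho\ge4w$. Both families are admissible. By (i), this change is made by a unitary $V$ on $R_1R_2$. By (ii), all spins of $R_1R_2$ outside $\mathcal B$ are then in the state $|0\rangle$. So the projection
$$P_{12}=V^*\big(|0\rangle\langle0|_{R_1R_2\setminus\mathcal B}\otimes1_{\mathcal B}\big)V$$
has rank $N_w$ on $R_1R_2$ and satisfies $P_{12}\Psi\approx\Psi$. By symmetry there is a projection $P_{23}$ of rank $N_w$ on $R_2R_3$ with $P_{23}\Psi\approx\Psi$.

On $R_1R_2R_3$, the Hilbert-Schmidt norm of their product satisfies
$$\|P_{12}P_{23}\|_2^2=\operatorname{Tr}_{R_2}\big[(\operatorname{Tr}_{R_1}P_{12})(\operatorname{Tr}_{R_3}P_{23})\big]\le N_w^2 .$$
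So $P_{12}P_{23}$ is within $\varepsilon_w$, in operator norm, of an operator of rank at most $N_w^2/\varepsilon_w^2$. Since $\Psi\approx P_{12}P_{23}\Psi$, the vector $\Psi$ is approximately fixed by a finite rank projection on $R_1R_2R_3$.

Because $\mathcal B$ has bounded dimension, any finite rank projection on a set $Y\cup\mathcal B$ is dominated by $P\otimes1_{\mathcal B}$ for some finite rank projection $P$ on $Y\setminus\mathcal B$. Apply this to each widened lens. All other spins of $M\setminus\mathcal B$ are in the state $|0\rangle$ by (ii). Hence $\Psi$ is approximately fixed by a finite rank projection on $M\cup\mathcal B$.

Undo the gates of the lenses and zigzags, and apply the remaining gates of the $U_i$. All of these act within $M\cup\mathcal B$. Removing $\mathcal B$ as before, we obtain a finite rank projection $P$ on $M$ with
$$P\,U_1\cdots U_k\,\xi\approx U_1\cdots U_k\,\xi .$$
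None of the operators involved depends on $\xi$. Taking $w$ large proves the proposition. ∎
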